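\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\av#1{[\![#1]\!]}

\title{Expansion to all orders in temperature of the correlation exponent of the diluted $2d$ $XY$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The decay of the disorder averaged pair correlation function of the site diluted $2d$ $XY$ model is studied with rigorous methods. For every concentration $p$ above the percolation threshold, we prove that the exponent $\eta$ has an asymptotic expansion to all orders in the temperature. It begins with $T/2\pi\sigma+\kappa T^2/4\pi\sigma^2$, where $\sigma$ is the conductivity of the percolation cluster and $\kappa$ is an explicit average over the currents in that cluster. Vortices contribute at no finite order, although the cluster has holes of every size. At weak dilution, the result corrects the spin-wave formula of Berche, Fari\~nas-S\'anchez, Holovatch and Paredes and accounts for the excess of their Monte Carlo values over that formula.
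\end{abstract}

\section{Introduction}

Below the Berezinskii-Kosterlitz-Thouless transition, the correlations of a planar magnet decay as a power of the distance. The exponent is not universal. It is lowered by a large spin stiffness, and raised by everything that softens the system: vacancies, the anharmonicity of spin waves, and bound vortices. These effects are coupled. Vacancies channel the phase gradient through narrow necks, where anharmonicity is strongest, and a large hole can host a vortex at almost no core energy.

Let us fix the model. Each site $z$ of the square lattice is occupied ($c_z=1$) with probability $p$ and vacant ($c_z=0$) otherwise, independently of the others. In units $J=k_B=1$,
\be
H=-\sum_{\langle z,z'\rangle}c_zc_{z'}\cos(\theta_z-\theta_{z'}).
\ee
We set $\theta=0$ outside a square $\Lambda$ and let $\Lambda\uparrow\Z^2$. The limit exists by Ginibre's inequality~\cite{Ginibre}. Writing $\E$ for the disorder average, we put
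\be
G_2(x)=\E\,c_0c_x\langle\cos(\theta_0-\theta_x)\rangle,\qquad
\eta^-=\liminf_{|x|\to\infty}\frac{-\ln G_2(x)}{\ln|x|},\qquad
\eta^+=\limsup_{|x|\to\infty}\frac{-\ln G_2(x)}{\ln|x|}.
\ee
Throughout, $p$ exceeds the site percolation threshold $p_c$.

Berche et al.~\cite{BFHP} found numerically that quasi-long-range order survives down to $p_c$. By averaging the harmonic Hamiltonian over the disorder, they obtained at weak dilution
\be\label{old}
\eta\simeq\frac{T}{2\pi\,[1-2(1-p)]}.
\ee
The harmonic calculation was later carried to higher orders in the disorder~\cite{KBH}. The stiffness has also been studied by effective medium theory~\cite{MBC}, and its relation at $T=0$ to the conductivity of a resistor network is classical~\cite{Kirkpatrick}. None of these approaches controls the vortices.

On the rigorous side, the pure model has power-law upper and lower bounds~\cite{MS,FS}, and a low temperature expansion for correlations at fixed distance~\cite{BFLLS}. Recent preprints give its Gaussian scaling limit at low temperature and the value $\eta=1/4$ at the transition~\cite{OAI}. For the diluted model, Dario and Garban~\cite{DG} proved $G_2(x)\ge{\rm const}/|x|$ at low temperature for all $p>p_c$. This was extended to the Villain interaction in ref.~\cite{DEG}, and Pei~\cite{Pei} proved that the transition line is locally Lipschitz. These works establish the phase but do not give its exponent.

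We address here the value of the exponent. We show that $\eta^+$ and $\eta^-$ have one and the same asymptotic power series in $T$, and we compute its first two terms, harmonic and anharmonic. Section~\ref{method} reduces the question to a resistor problem, and section~\ref{results} states and proves the theorem. The technical proofs are in the appendices.

\section{Determination of the exponent from a resistor network}\label{method}

Below, $T$ is small and $C$ denotes constants that depend at most on $p$. A quantity is \emph{negligible} if it is $O(T^n)$ for every $n$, with constants depending only on $n$ and $p$.

The Boltzmann weight of a bond is a superposition of Villain weights~\cite{Yor,AHPS}:
\be\label{mix}
e^{\cos\theta/T}\propto\int\mu(dt)\sum_{k\in\Z}e^{-tk^2/2+ik\theta},
\ee
where $\mu$ is the Hartman-Watson probability law on $(0,\infty)$. We regard $t$ as a resistance and $k$ as a current. Write $t=T(1+s)$ and $\delta=T^{1/3}$. Let $\bar\mu$ be the law $\mu$ conditioned on the \emph{window} $|s|\le\delta$.

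\begin{lemma}\label{HW}
{\rm(a)} $\int_{|s|>\delta}(1+t^{-2})\,d\mu\le e^{-T^{-1/3}/C}$.

{\rm(b)} The cumulants $\lambda_r$ of $s$ under $\bar\mu$ have asymptotic series in integer powers of $T$, with $\lambda_1=T/2+O(T^2)$, $\lambda_2=T/3+O(T^2)$ and $\lambda_r=O(T^2)$ for $r\ge3$.
\end{lemma}

Suppressing the vortices amounts to letting the currents be real numbers. This leads to the following model. Take a finite connected graph with two terminals, base resistances $r_e>0$, and a set $\cA$ of \emph{fluctuating} bonds. Put $t_e=Tr_e(1+s_e)$, with $s_e=0$ outside $\cA$. The law of $s$ is
\be\label{nu}
\nu(ds)\propto Z_{\rm sw}(t)\prod_{e\in\cA}\bar\mu(ds_e),\qquad
Z_{\rm sw}(t)=\int_{{\rm div}\,k=0}e^{-\frac12\sum_et_ek_e^2}\,dk .
\ee
Let $\cR(t)$ be the effective resistance between the terminals. For the base resistances, denote it by $\cR_0$, the unit current by $i_e$, and the effective resistance between the ends of $e$ by $R_e$.

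\begin{proposition}\label{expansion}
{\rm(a)} There are numbers $A_k$, independent of $T$, such that for every $n$
\be
\Big|\nu(\cR)-\sum_{k=1}^nA_kT^k\Big|\le C_nT^{n+1}\cR_0,\qquad|A_k|\le C_k\cR_0 .
\ee
The constants do not depend on the network. Moreover $A_1=\cR_0$ and $A_2=\frac12\sum_{e\in\cA}R_ei_e^2$.

{\rm(b)} Let a random set of bonds be marked. Remove the marked bonds from $\cA$ and multiply their base resistances by random factors $D_e^2$. Suppose that $\sup_e\E[(D_e^2+D_e^{-2})1_{e\,\rm marked}]$ is negligible. Replace also $\bar\mu$ by a law proportional to $e^{hs}\bar\mu$, with $h$ negligible. Then the mean over the marks of the new value of $\nu(\cR)$ differs from the old value by a negligible relative error, uniformly in the network.
\end{proposition}

Part (b) requires no independence between the marks.

Let $\cC$ be the set of bonds of the infinite occupied cluster, and let $K\ge2$. The \emph{$K$-network} is the square lattice in which the bonds of $\cC$ fluctuate, with $r_e=1$, and all other bonds have the fixed resistance $KT$.

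\begin{proposition}\label{unique}
For almost every dilution, the laws $\nu$ of the $K$-network in growing squares have the same limit for free and wired boundaries. Averaged over the dilution, the limiting field $(t_e)$ is stationary and ergodic, and has the symmetries of the lattice.
\end{proposition}

For a stationary function $f_e$ of the bonds, let $\av f$ be the expectation of its sum over one horizontal and one vertical bond. Let $d_e$ be the horizontal displacement along $e$. The sheet resistance $\Omega$ of a field $(t_e)$ is defined by
\be\label{var}
\Omega^{-1}=\inf_\chi\av{(d_e+\nabla_e\chi)^2/t_e},
\ee
where $\chi$ runs over the bounded stationary functions of the field. We use one result of homogenization theory. If $(t_e)$ is stationary, ergodic, has the symmetries of the lattice and is bounded away from $0$ and $\infty$, then the resistance between $0$ and $x$ satisfies
\be\label{hom}
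\E\,\cR(0,x)=\big(\Omega/\pi+o(1)\big)\ln|x|.
\ee
This follows from the asymptotics of the potential kernel~\cite{ADS}: $\cR(0,x)$ is a sum of two such kernels, and $\cR(0,x)/\ln|x|$ is bounded. Let $\Omega_K(T)$ be the sheet resistance of the field of proposition~\ref{unique}.

\begin{proposition}\label{bounds}
Uniformly in $K\ge K_T=\exp(T^{-1/5})$, both $\eta^-$ and $\eta^+$ are equal to $\Omega_K(T)/2\pi$ up to a negligible relative error.
\end{proposition}

The delicate half is the lower bound on $G_2$, since the Fr\"ohlich-Spencer expansion does not apply directly to a graph with arbitrarily large faces. Our strategy is the following.

i) Hide the configuration in the rare blocks which are badly connected, and in a much larger number of decoy blocks. A hidden block is then very likely to be well connected.

ii) Replace the uncertain connections by certain but weaker ones, through a correlation inequality. The repaired network contains a complete coarse lattice.

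iii) Control the vortices of the repaired network by the Fr\"ohlich-Spencer estimate for that coarse lattice.

iv) Show by proposition~\ref{expansion}(b) that the repairs change no order of the spin-wave expansion.

\section{Low temperature behaviour of the exponent}\label{results}

Place a unit resistor on each bond of $\cC$. The conductivity of this network is
\be\label{sigma}
\sigma(p)=\inf_\chi\av{1_{e\in\cC}\,(d_e+\nabla_e\chi)^2},
\ee
and it is positive for $p>p_c$~\cite{Kesten}. Along a minimizing sequence, $d_e+\nabla_e\chi$ converges in mean square on $\cC$. Its limit $I_e$ is the current driven by a unit electric field. With $R_e$ the effective resistance of $\cC$ between the ends of $e$, define
\be
\kappa(p)=\av{1_{e\in\cC}\,R_e\,I_e^2}.
\ee
Since $\frac12\le R_e\le1$, we have $\sigma/2\le\kappa\le\sigma$.

\begin{theorem}
For every $p\in(p_c,1]$ there are numbers $\eta_k(p)$ such that, for every $n$, as $T\to0$,
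\be\label{main}
\eta^\pm(T,p)=\sum_{k=1}^n\eta_k(p)\,T^k+O(T^{n+1}).
\ee
The first two coefficients are
\be\label{coeff}
\eta_1=\frac1{2\pi\sigma(p)},\qquad\eta_2=\frac{\kappa(p)}{4\pi\sigma(p)^2}.
\ee
All of them obey $|\eta_k(p)|\le C_k/\sigma(p)$, with $C_k$ independent of $p$.
\end{theorem}

\begin{proof}
Apply proposition~\ref{expansion}(a) to the $K$-network in a free square, with terminals $0$ and $x$. Average over the dilution and divide by $2\ln|x|$. Let the square increase to $\Z^2$, and then let $|x|\to\infty$. By proposition~\ref{unique} and (\ref{hom}), the resistance term tends to $\Omega_K(T)/2\pi$. Likewise $\E\cR_0/(2\ln|x|)$ tends to $1/2\pi\sigma_K$, where $\sigma_K\ge\sigma$ is the conductivity for the base resistances.

The coefficients are bounded and independent of $T$. A diagonal choice of subsequences therefore makes all of them converge in these two limits, and in the further limit $K\to\infty$. The remainder stays below $C_nT^{n+1}/\sigma$. At each $T$, proposition~\ref{bounds} holds for all large $K$. This gives (\ref{main}) and the bounds on $\eta_k$.

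Exchanging the infima over $K$ and $\chi$ shows that $\sigma_K\downarrow\sigma$, which gives $\eta_1$. To identify $\eta_2$, let $R^K_e$ and $I^K_e$ be the analogues of $R_e$ and $I_e$ for the base resistances. Give the bonds of $\cC$ the resistances $1+uR_e^K$, with $|u|<1/2$. In infinite volume, $2A_2$ is the derivative of $\cR(0,x)$ with respect to $u$ at $u=0$. Now $\cR(0,x)$ is concave in $u$, and by (\ref{var}) the sheet resistance has derivative $\av{1_\cC R^K(I^K)^2}/\sigma_K^2$. Derivatives of concave functions converge wherever the limit is differentiable. Hence (\ref{hom}) gives
\[
\frac{\E A_2}{2\ln|x|}\longrightarrow\frac{\av{1_\cC R^K(I^K)^2}}{4\pi\sigma_K^2}.
\]
As $K\to\infty$, the $I^K$ form a minimizing sequence for (\ref{sigma}), so they tend to $I$ in mean square on $\cC$. Also $R^K_e\uparrow R_e\le1$, because $\cC$ is recurrent. This proves (\ref{coeff}).
\end{proof}

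At $p=1$ we have $\sigma=1$ and $\kappa=1/2$, and we recover the familiar $\eta=\frac{T}{2\pi}(1+T/4+\dots)$. Near $p_c$, the theorem shows that no coefficient diverges faster than the first one.

Let us now discuss weak dilution. The choice $\chi=0$ in (\ref{sigma}) gives $\sigma\le p^2$, which is (\ref{old}) to first order in $1-p$. It does not let the phase relax around a vacancy. Take instead $\chi(z)=\sum_{z'\,\rm vacant}g(z-z')$, with $g$ of finite support. To first order in $1-p$, the bound on $\sigma$ becomes
\[
1+(1-p)\Big[-2-2\big(g(1,0)-g(-1,0)\big)+\sum_{e\not\ni0}(\nabla_eg)^2\Big].
\]
The infimum of the bracket is $-2-R'$, where $R'$ is the resistance between $(\pm1,0)$ in the lattice without the origin. In the full lattice this resistance is $2-4/\pi$, and by symmetry the origin acts as a parallel resistor of value $2$. Thus $R'=\pi-2$, and
\be
\sigma(p)\le1-\pi(1-p)+o(1-p).
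\ee
This is the known first order term of the conductivity~\cite{WL}. The inequality alone, combined with the theorem, excludes the coefficient $2$ in (\ref{old}).

Table~\ref{tab} illustrates the difference. The new values lie within the published error bars, whereas (\ref{old}) falls below them, by several error bars at the larger dilutions.

\begin{table}[ht]
\centering
\begin{tabular}{ccccc}
\hline
$p$&$T$&Monte Carlo~\cite{BFHP}&eq.~(\ref{old})&eq.~(\ref{coeff})\\
\hline
0.96&0.08&0.016(2)&0.0138&0.0149\\
0.96&0.16&0.032(2)&0.0277&0.0303\\
0.92&0.08&0.018(2)&0.0152&0.0173\\
0.92&0.16&0.036(2)&0.0303&0.0354\\
0.88&0.08&0.021(2)&0.0168&0.0208\\
0.88&0.16&0.043(2)&0.0335&0.0425\\
\hline
\end{tabular}
\caption{Published values of $\eta$ and the two formulas. The last column is $\eta_1T+\eta_2T^2$ with the weak dilution approximations $\sigma\simeq1-\pi(1-p)$ and $\kappa\simeq\sigma/2$.}
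\label{tab}
\end{table}

\section{Conclusions}

At every concentration above the percolation threshold, the correlation exponent of the diluted $XY$ model is given to all orders in $T$ by anharmonic spin waves on the percolation cluster. The first two orders are determined by the currents and bond resistances of that cluster. The vortices trapped in holes do not appear in the series.

The result concerns the disorder averaged correlation function. We have shown that $\eta^+-\eta^-$ is smaller than every power of $T$, but not that it vanishes. We make no claim about the convergence of the series or about the transition line.

\appendix

\section{Inequalities for Gaussian sums over currents}

Consider a finite graph with resistances $t_e$, and put $\|u\|^2=\sum_et_eu_e^2$ for a real flow $u$. Let $\cL$ be the lattice of integer flows without divergence, and define
\[
Z(u)=\sum_{k\in\cL}e^{-\|k+u\|^2/2},\qquad\Phi(u)=-\ln\frac{Z(u)}{Z(0)}.
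\]
The Villain correlation between two terminals is $e^{-\Phi(v)}$, where $v$ is any integer unit flow between them. Brackets now denote averages over $k\in\cL$. If $u_e$ is the flow equal to $1/t_e$ on $e$ and to zero elsewhere, then
\be\label{hess}
2\Phi(\epsilon u_e)=\epsilon^2\big(1/t_e-\langle k_e^2\rangle\big)+o(\epsilon^2).
\ee
A \emph{routing} of a network $N'$ into a network $N$ sends vertices to vertices and bonds to walks between the images of their ends. It defines a linear map $\pi$ on flows, and it is \emph{admissible} if $\|\pi u\|_N\le\|u\|_{N'}$ for all $u$.

\begin{lemma}\label{gauss}
{\rm(a)} $\Phi\ge0$, $\Phi(v)\ge\cR/2$, and $\sqrt{2\Phi(u+w)}\le\sqrt{2\Phi(u)}+\|w\|$.

{\rm(b)} $\Phi(u_1+\dots+u_n)\le2n\sum_a\Phi(u_a)$.

{\rm(c)} $\Phi_N(\pi u)\le\Phi_{N'}(u)$ for an admissible routing.

{\rm(d)} ${\rm Cov}(k_e^2,k_f^2)\ge0$.
\end{lemma}

\begin{proof}
Split $u$ into its components orthogonal and parallel to $\cL$. Poisson summation then gives the first two claims of (a). The Hessian of $\Phi$ is the form $\|\cdot\|^2$ minus a covariance. Together with $\Phi\ge0$, this bounds the dual norm of $\nabla\Phi$ by $\sqrt{2\Phi}$, and the third claim follows.

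Regev and Stephens-Davidowitz~\cite{RSD} prove, for any lattice, statement (d) and the inequality $\Phi(u+w)+\Phi(u-w)\le2\Phi(u)+2\Phi(w)$. They also prove that $\Phi$ increases with the quadratic form and under passage to a sublattice. (Lattices of lower rank are obtained as limits.) Iterating the inequality gives (b). For (c), lower the form of $N'$ to $(1-\epsilon)\|\pi\cdot\|_N^2+\epsilon\|\cdot\|_{N'}^2$ and let $\epsilon\to0$. The limit is the function $\Phi$ of the sublattice $\pi\cL'\subset\cL$, evaluated at $\pi u$.
\end{proof}

In a \emph{mixed} network, a bond has the weight $w_e(k)=\int e^{-tk^2/2}\mu_e(dt)$. It is \emph{frozen} if $\mu_e$ is a point mass. The correlation $G$ is the mean of $e^{-\Phi(v)}$ under the \emph{annealed law}, which is proportional to $Z(0)\prod_e\mu_e(dt_e)$. By (\ref{mix}), the $XY$ model is a mixed network.

\begin{lemma}\label{mono}
$G$ decreases if a bond is deleted, or frozen at a value above the support of $\mu_e$. Also $G_N\ge G_{N'}$ if $N$ and $N'$ have the same unfrozen bonds, and a routing which fixes these bonds and respects the terminals is admissible for all $t$.
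\end{lemma}

\begin{proof}
By lemma~\ref{gauss}(d), $\ln Z(0)$ is supermodular in $t$, so the annealed law satisfies the FKG inequality. By lemma~\ref{gauss}(c), $e^{-\Phi(v)}$ decreases with $t$. This gives the first claim. For the second, lemma~\ref{gauss}(c) and (\ref{hess}) give $\langle k_e^2\rangle_N\ge\langle k_e^2\rangle_{N'}$ on the unfrozen bonds. So $Z_N(0)/Z_{N'}(0)$ decreases with $t$, and we conclude by FKG and lemma~\ref{gauss}(c).
\end{proof}

The next lemma is a Wells-type inequality. The use of such inequalities against quenched dilution is due to Dario and Garban~\cite{DG}; see also refs.~\cite{DEG,Pei}.

\begin{lemma}\label{wells}
Let $\tau\le1$. In a mixed network, let a bond $b$ be absent with probability at most $e^{-12/\tau}$, and frozen at $\tau/2$ otherwise. Then the mean of $G$ is at least its value when $b$ is frozen at $\tau$.
\end{lemma}

\begin{proof}
Compare the weights $w_b(k)=e^{-\tau k^2/4}+\epsilon1_{k=0}$, where $\epsilon=e^{-\pi^2/\tau}$, and $w_b'(k)=e^{-\tau k^2/2}$. Put $w_e'=w_e$ on the other bonds. On integers of equal parity define $\cK_e(a,a')=w_e(\frac{a+a'}2)w'_e(\frac{a-a'}2)$, and let $\cK=\prod_e\cK_e$. Pass to the sum and the difference of the currents in the two systems. This shows that $G(w)-G(w')$ is a positive multiple of
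\[
\sum_{S}\ \sum_{\xi,\xi'\in S}\big[\cK(\xi,\xi')-\cK(\xi,-\xi')\big]
=\frac12\sum_S(1_S-1_{-S})\cdot\cK\,(1_S-1_{-S}),
\]
where $S$ runs over the cosets of $2\cL$ in $\cL+v$. This is nonnegative if every $\cK_e$ is positive semidefinite. For $e\ne b$, that holds because
\[
\cK_e=\iint e^{-(t+t')(a^2+a'^2)/8}\cosh\frac{(t-t')aa'}4\,d\mu_e(t)\,d\mu_e(t').
\]
For the bond $b$,
\[
\cK_b=e^{-\tau a^2/8}\,e^{-\tau(a-a')^2/16}\,e^{-\tau a'^2/8}+\epsilon\,1_{a'=-a}\,e^{-\tau a^2/2}.
\]
By Poisson summation, the Fourier transform of the convolution kernel in the middle is at least $\epsilon$. So the first term dominates $\epsilon\,{\rm diag}(e^{-\tau a^2/4})$, and the second is bounded below by the negative of this matrix. Hence $G(w)\ge G(w')$.

Finally, $G(w)$ is a convex combination of the correlations with $b$ frozen at $\tau/2$ and with $b$ absent. Since $\Phi\ge0$, the other bonds contribute at most as much weight to $k_b=n$ as to $k_b=0$. The absent state therefore has weight at least $\epsilon/(2+\sqrt{4\pi/\tau})\ge e^{-12/\tau}$. Lemma~\ref{mono} completes the proof.
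\end{proof}

\begin{lemma}\label{FS}
Consider a wired square of $\Z^2$ with all resistances equal to a small $\tau$. For every real flow $u$ without divergence, $\Phi(u)\le e^{-1/C\tau}\sum_e{\rm dist}(u_e,\Z)^2$.
\end{lemma}

\begin{proof}
Write $2\pi u$ as the gradient of a function $f$ on the dual square. Then $Z(u)$ is the partition function of an integer height field with free boundary, shifted by $f$. Approximate the integrality constraints by Fej\'er kernels.

We use the Fr\"ohlich-Spencer expansion~\cite{FS}, in the form of Theorem~1.6 of ref.~\cite{KP}. It writes this partition function as a convex combination of Gaussian integrals of products
\[
\prod_q\big[1+z_q\cos(\phi\cdot\bar q+f\cdot q)\big].
\]
The convex weights and $z_q$, $\bar q$, $q$ do not depend on $f$. Each $q$ is a neutral integer charge distribution, of diameter $d_q$, and
\[
|z_q|\le\exp\big[-(|q|^2+\log_2(d_q+1))/C\tau\big].
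\]
Each $q$ is supported in a ball $B_q$ of radius less than $2d_q$. Within one product, the balls for which $d_q+1$ lies in the same dyadic interval are disjoint.

Reduce $f\cdot q$ modulo $2\pi$ to $f_q\in[-\pi,\pi]$. Apply Jensen's inequality in the positive measure given by the product at $f=0$. The terms linear in $f_q$ vanish by the symmetry $\phi\to-\phi$. So the shift multiplies each integral by at least $\exp(-C\sum_q|z_q|f_q^2)$. As $q$ is neutral and integer valued,
\[
f_q^2\le C|q|^4d_q^2\sum_{e\subset B_q}{\rm dist}(u_e,\Z)^2.
\]
Summing over the dyadic scales proves the lemma.
\end{proof}

\section{Spin-wave calculation to all orders}

\paragraph{Proof of lemma~\ref{HW}.}
Condition a planar Brownian motion, started at $T^{-1/2}$, to have the same modulus at time $1$. Its final angle $\vartheta$ has density proportional to $e^{\cos\vartheta/T}$. Given the modulus of the path, the winding angle is Gaussian with variance
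\[
t=T\int_0^1|1+w_u|^{-2}du,\qquad w_u=u(e^{i\vartheta}-1)+\sqrt T\,B_u,
\]
where $B$ is a standard planar bridge independent of $\vartheta$. This is (\ref{mix}), as in ref.~\cite{Yor}.

The event $|s|>\delta$ requires $\sup|w|>\delta/4$, which has probability at most $Ce^{-\delta^2/CT}$. Also $T/t\le(1+\sqrt T\sup|B|)^2$. The Cauchy-Schwarz inequality gives (a).

For (b), expand $s$ in $\vartheta$ and $\sqrt TB$ on the complementary event. Only terms of even degree in each contribute to the moments, and Laplace's method expands the moments of $\vartheta$ in powers of $T$. To second order,
\[
|1+w|^{-2}-1=-2\,{\rm Re}\,w-|w|^2+4({\rm Re}\,w)^2.
\]
The leading mean is therefore $T\int_0^1[u-u^2+2u(1-u)]du=T/2$, and the leading variance is $4T\,{\rm Var}\int_0^1{\rm Re}\,B_u\,du=T/3$. Finally $\lambda_r=O(T^{r/2})$, and only integer powers occur. \qed

\paragraph{Proof of proposition~\ref{expansion}.}
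Let $\Pi$ be the Euclidean projection onto the vectors $(\sqrt{r_e}k_e)$ with ${\rm div}\,k=0$. Put $j^0_e=\sqrt{r_e}\,i_e$, so that $|j^0|^2=\cR_0$ and $\Pi j^0=0$. Set $P=1_\cA\Pi1_\cA$ and $j=1_\cA j^0$, and regard $s$ as a diagonal matrix. Thomson's principle and Gaussian integration give
\be\label{RU}
\cR/T=\cR_0+j\cdot s(1+Ps)^{-1}j,\qquad Z_{\rm sw}\propto e^U,\qquad U=-\tfrac12\ln\det(1+Ps).
\ee

\emph{Diagrams.} Given a partition of $\{0,\dots,r\}$ and functions $f_a$ on the bonds, consider the diagram
\be\label{trail}
\sum j_{e_0}P_{e_0e_1}\cdots P_{e_{r-1}e_r}j_{e_r}\prod_af_a(e_a).
\ee
The sum is over all bond labels such that $e_a=e_{a'}$ whenever $a$ and $a'$ lie in one class. Its modulus is at most $|j|^2\prod_a\sup|f_a|$, which is a special case of a bound of Mingo and Speicher~\cite{Mingo}.

To see this, run along the chain with one memory register for each class that has several elements. At the first visit of the class apply the isometry $|e\rangle\mapsto|e\rangle\otimes|e\rangle$. At intermediate visits project onto equal labels, and at the last visit apply the adjoint of the isometry. Then (\ref{trail}) is a matrix element of a product of such contractions, of diagonal operators $f_a$, and of operators $P\otimes1$.

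Call (\ref{trail}) a \emph{monomial} when $f_a(e)=s_e^{n_a}$. Fix an integer $n$. Up to $O(\delta^n|j|^2)$, the last term of $\cR/T$ in (\ref{RU}) is a finite sum of monomials. Moreover $\partial_e^kU$ is a constant times $([(1+Ps)^{-1}P]_{ee})^k$. It is thus bounded, and equal up to $O(\delta^n)$ to a finite sum of products of closed chains based at $e$.

\emph{Recursion.} Write a monomial of positive degree as $\sum_es_eg_e(s)$, by singling out one factor $s$. The cumulant expansion~\cite{KKP} states that, for one variable with $|s|\le\delta$, the mean of $sf(s)$ equals that of $\sum_{k\le n}\lambda_{k+1}f^{(k)}(s)/k!$ up to $O(\delta^{n+2}\sup|f^{(n+1)}|)$. Applied to the variable $s_e$ with $f=e^Ug_e$, it gives
\be\label{rec}
\nu\Big(\sum_es_eg_e\Big)=\sum_{k=0}^n\frac{\lambda_{k+1}}{k!}\,\nu\Big(\sum_e(\partial_e+\partial_eU)^kg_e\Big)+O(\delta^n|j|^2).
\ee

To justify the error term, note that a derivative $\partial_e$ lowers one power of $s$ and merges two classes. Hence $\sum_e|\partial_e^kg_e|\le C_k|j|^2$, as one sees by absorbing the signs into one $f_a$. The same bound holds with a supremum over $s_e$ in each term, by the finite Taylor expansion of the polynomial $g_e$. The factor $e^U$ varies by a bounded ratio with $s_e$.

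A closed chain based at $e$ can be inserted in (\ref{trail}) at a visit of $e$. So the right side of (\ref{rec}) again consists of monomials, up to the same error, and each carries a factor $\lambda_{k+1}=O(\delta)$. After $n$ iterations,
\be\label{diagrams}
\nu(\cR)/T=\cR_0+\sum_\gamma p_\gamma(\lambda_1,\dots,\lambda_{n+1})\,F_\gamma(P,j)+O(\delta^n\cR_0).
\ee
Here the $F_\gamma$ are finitely many diagrams with all $f_a=1$, and the $p_\gamma$ are polynomials. Neither this list of diagrams nor the polynomials depend on the network. Lemma~\ref{HW}(b) now gives the expansion.

In fact each use of (\ref{rec}) produces a factor $O(T)$. The contributions of order $T$ to (\ref{diagrams}) therefore come only from $j\cdot sj$ and $-j\cdot sPsj$. They add up to
\[
\sum_ej_e^2\big(\lambda_1-\tfrac12\lambda_2P_{ee}-\lambda_2P_{ee}\big)=\frac T2\sum_ej_e^2(1-P_{ee})+O(T^2\cR_0).
\]
Since $1-\Pi_{ee}=R_e/r_e$, this gives $A_2$ and proves (a).

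\emph{Stability.} Let $\epsilon^2$ be the supremum in (b), put $D_e=1$ on the unmarked bonds, and use primes for the marked network. The range of $\Pi'$ is $D\,{\rm ran}\,\Pi$, and its kernel is $D^{-1}\ker\Pi$. Hence, for any fixed vector $a$,
\[
|(\Pi'-\Pi)a|\le|(D-1)\Pi a|+|(D^{-1}-1)(1-\Pi)a|.
\]
Also $j^{0\prime}=(1-\Pi')Dj^0$. It follows that
\[
\E|(P'-P)a|^2\le C\epsilon^2|a|^2,\qquad\E|j^{0\prime}-j^0|^2+\E|j'-j|^2\le C\epsilon^2\cR_0.
\]
The first bound extends to $(P'-P)\otimes1$.

In the operator form of $F_\gamma$, replace the factors one at a time, keeping the unprimed ones on the right. Each difference $P'-P$ then acts on a nonrandom vector, and the primed operators on its left are contractions. Thus $\E|F_\gamma(P',j')-F_\gamma(P,j)|\le C_\gamma\epsilon\cR_0$. The tilt changes each cumulant by $O(h)$. Since $\nu(\cR)\ge T\cR_0/2$, part (b) follows from (\ref{diagrams}). \qed

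\paragraph{Proof of proposition~\ref{unique}.}
Let $y_e$ be the resistance between the ends of $e$ in the rest of the network. Given the other variables, the law of $t_e$ is proportional to $(t_e+y_e)^{-1/2}\bar\mu$, which increases stochastically with $y_e$. By Rayleigh's and Holley's inequalities, the conditional law in a square $Q$, given any exterior, lies between the wired and the free laws of $Q$. These two laws therefore have monotone limits. Couple them so that $s^{\rm w}\le s^{\rm f}$, and let $\Sigma$ be the mean of $\sum_e(s^{\rm f}_e-s^{\rm w}_e)$.

The conditional mean of $s_e$ is a $C\delta^2$-Lipschitz function of $T/(T+y_e)$. This quantity is in turn a Lipschitz function of $s_e$ and of
\[
g_e=\frac{T}{t_e+y_e}=[(1+\Pi s)^{-1}\Pi]_{ee}.
\]
We have $\sum_e|\partial g_e/\partial s_f|=\sum_e[(1+\Pi s)^{-1}\Pi]_{ef}^2\le4$. At fixed $s$, wiring increases each $t_e/(t_e+y_e)$. The sum of these numbers over all bonds is the dimension of the cycle space, which grows by at most $|\partial Q|$. Therefore $\Sigma\le C\delta^2(|\partial Q|+\Sigma)$, and $\Sigma\le C|\partial Q|$.

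By stationarity, the two limits have equal means almost surely. As they are ordered, they coincide. The same two-sided comparison shows that distant local functions of $t$ decorrelate given the dilution. Since the dilution is mixing, so is the joint law. The symmetries are inherited from the construction. \qed

\section{Upper bound on the correlation function}

We prove the lower bound on $\eta^-$ in proposition~\ref{bounds}. Fix $T$, $K$ and a small $\alpha>0$. Consider the annulus $L<|z|<(1+\alpha)L$, with its inside and its outside contracted to two terminals. Let $G_L$ be the $XY$ correlation between these terminals.

Around both $0$ and $x$, take such annuli with radii $L_{k+1}=(1+\alpha)L_k+3$, up to radius $|x|/3$. Contract the regions between them. By Ginibre's inequality this increases the correlation, which then factorizes. Distinct annuli involve independent occupation variables, so
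\be\label{prod}
G_2(x)\le\prod_k(\E\,G_{L_k})^2.
\ee

With probability $1-o(1)$ as $L\to\infty$, no finite cluster joins the two terminals. Only the bonds of $\cC$ then affect $G_L$. By lemma~\ref{mono}, we increase $G_L$ by giving all other bonds the resistance $KT$. By lemma~\ref{gauss}(a), it is then at most the annealed mean of $e^{-\cR/2}$.

Poisson summation shows that $Z(0)/Z_{\rm sw}$ increases with $t$. The law proportional to $Z_{\rm sw}\prod\mu$ satisfies FKG, by the form $(t_e+y_e)^{-1/2}$ of its conditional densities. So the mean of $e^{-\cR/2}$ increases if we replace $Z(0)$ by $Z_{\rm sw}$. It increases again if we condition all $s_e$ to be at most $\delta$.

Under this last law, mark the bonds with $s_e<-\delta$ and put $D_e^2=t_e/T$ on them. The conditional density of $t_e$ with respect to $\mu$ is at most $C(T/t_e)^{1/2}$. By lemma~\ref{HW}(a), the marks satisfy the hypothesis of proposition~\ref{expansion}(b). Given the marks and their values, the other resistances have the law $\nu$ of the marked network. Furthermore $\cR\le CK\alpha$ for large $L$, by Rayleigh's principle. From $e^{-\cR/2}\le1-\cR/2+\cR^2/8$ we get
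\be\label{GL}
\E\,G_L\le1-\tfrac12(1-CK\alpha)(1-\epsilon)\,\E\,\nu(\cR)+o(1),
\ee
where $\epsilon$ is negligible and $\nu$ refers to the $K$-network in the annulus.

To bound $\E\,\nu(\cR)$, choose a bounded, continuous, local $\chi_1$ which nearly attains (\ref{var}), and let $\chi_2$ be its rotated copy. Use the trial potential
\[
V+\chi_1\partial_1V+\chi_2\partial_2V,\qquad V(z)=\frac{\ln(|z|/L)}{\ln(1+\alpha)}.
\]
Imposing the values $0$ and $1$ on the terminals costs an energy $O(1/L)$. Far from the boundaries, the local law of $t$ tends to the limit of proposition~\ref{unique}, by the two-sided comparison in its proof. The terms in $\partial_1V\partial_2V$ vanish on integration over the angle. Thus
\[
\limsup_{L\to\infty}\E\,\nu(1/\cR)\le\frac{2\pi}{\Omega_K\ln(1+\alpha)}.
\]
Jensen's inequality turns this into a lower bound on $\E\,\nu(\cR)$. There are $(1+o(1))\ln|x|/\ln(1+\alpha)$ values of $k$ in (\ref{prod}). Inserting (\ref{GL}) and letting $\alpha\to0$, we obtain $\eta^-\ge(1-\epsilon)\Omega_K/2\pi$.

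\section{Lower bound on the correlation function}

We prove the upper bound on $\eta^+$. Fix $x$, a square $\Lambda_0$ containing $0$ and $x$, and a much larger $\Lambda$. The exterior of $\Lambda$ is contracted to one vertex, and vacant sites carry free angles. Constants $C_T$ may depend on $T$ and $p$, but not on $x$, $\Lambda_0$, $\Lambda$ or $K$.

\paragraph{Restriction to the window.}
As a function of one resistance, $Z(0)=\sum_nz_ne^{-t_en^2/2}$, with $0\le z_n\le z_0$. It lies between $z_0$ and $z_0(1+\sqrt{2\pi/t_e})$. By lemma~\ref{HW}(a), the annealed probability that $t_e$ is outside the window, given all other resistances, is at most $\rho_1=e^{-T^{-1/3}/C}$. The set of such bonds is therefore dominated by an independent set of density $\rho_1$.

Condition on this set and delete it. By lemma~\ref{mono}, the $XY$ correlation between any two sites is at least the mean correlation $G_X$ of the following model. Each bond is \emph{cut} independently with probability $\rho_1$, and the uncut bonds between occupied sites have the law $\bar\mu$. We write $X$ for the collection of occupation and cut variables, ordered so that occupied and uncut are the larger values.

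\paragraph{Hidden blocks.}
Put $\ell=\lceil T^{-1/4}\rceil$ and tile the plane by $\ell\times\ell$ blocks $S_n$. Let $S_n^+$ be the concentric square of side $3\ell$, and let $n(z)$ index the block containing $z$. If $S_n^+\setminus S_n$ contains an occupied circuit around $S_n$, select one such circuit and a site $o_n$ on it, by a fixed rule depending only on $S_n^+$. Otherwise let $o_n$ be a fixed site of $S_n$.

For a bond $b=(n,n')$ of the coarse lattice, put $\Delta_b=S_n^+\cup S_{n'}^+$. Call $b$ \emph{good} if both circuits exist and no bond of $\Delta_b$ is cut. This event is increasing. When it occurs the two circuits intersect, so $o_n$ and $o_{n'}$ are joined in $\Delta_b$ by an open path $\gamma_b$ of length at most $12\ell^2$. We select this path by a fixed local rule too.

Each $\Delta_b$ meets at most $m$ others, with $m$ an absolute constant. For $p>p_c$, vacant paths with diagonal steps allowed have exponentially decaying crossing probabilities~\cite{Kesten,Grimmett}. So $b$ is bad with probability at most $\rho^{2m+3}$, where $\rho=e^{-\ell/C}$. We use a finite wired coarse square which contains every $n$ such that $S_n^+$ meets $\Lambda$.

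Give the coarse bonds labels, independently given $X$. A bad bond has label $2$. A good bond has label $0$, $1$ or $2$ with probabilities $1-\rho-\rho^2$, $\rho$ and $\rho^2$. This thinning is in the spirit of ref.~\cite{LSS}. Let $M$ be the set of bonds with a nonzero label, and $W$ the set with label $2$. The \emph{hidden region} is $Y=\bigcup_{b\in M}\Delta_b$. Each $b$ belongs to $M$ with probability at most $3\rho$. We need two properties.

(P1) \emph{Given $M$ and the variables of $X$ not contained in any $\Delta_b$ with $b\in M$, the set $W$ is dominated by an independent subset of $M$ of density $2\rho$.}

To prove this, fix $b\in M$ and condition on all other labels and on $X$ outside $\Delta_b$. The other labels multiply the product law in $\Delta_b$ by a weight proportional to $1_Bg$. Here $B$ is an increasing event, which comes from the labels $0$ and $1$, and $\rho^{2m}\le g\le1$ comes from the labels $2$. By Harris' inequality, the odds of label $2$ against label $1$ at $b$ are at most
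\[
\rho+\frac{\rho^{2m+3}}{\rho^{2m+1}(1-\rho^{2m+3})}\le2\rho.
\]

(P2) \emph{One can couple $X$ to a site percolation $\tilde X$ of density $p$, independent of $M$, such that every site outside $Y$ which is occupied in $\tilde X$ is occupied in $X$.}

Indeed, condition on $M$ and on the variables contained in the $\Delta_b$ with $b\in M$. The other variables then have the product law conditioned on the increasing event that all $b\notin M$ are good. Harris' inequality and Strassen's theorem give the coupling outside $Y$. Inside $Y$, sample $\tilde X$ afresh.

\paragraph{The repaired network.}
Let $M'$ be the set of coarse bonds $b$ such that $\Delta_b$ meets $Y$. Put $\tau=A/\ell$, with a large constant $A=A(p)$, and note that $\ell^2T\ll\tau$. Build a network from two kinds of bonds.
\begin{itemize}
\item The open bonds of $X$ with both ends outside $Y$. Those inside some $\Delta_b$ with $b\in M'$ are frozen at $4T$. The others keep the law $\bar\mu$.
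\item One new bond of resistance $\tau/2$ for each $b\in M'\setminus W$.
\end{itemize}
A coarse vertex $n$ is represented by $o_n$ if one of its bonds is outside $M'$, and by a new vertex otherwise. The coarse boundary vertex is the boundary vertex of $\Lambda$. The terminals are the representatives of $n(0)$ and $n(x)$. This network is determined by $W$ and by the conditioning data of (P1).

In the model $X$, freeze at $2T$ every open bond which is not an unfrozen bond of the new network. Route each new bond along its path $\gamma_b$, which exists because $b\notin W$. This routing is admissible, since on a bond shared by several flows
\[
2T\Big(k_e+\sum_b\pm k_b\Big)^2\le4Tk_e^2+4T(m+1)\sum_bk_b^2
\]
and $48(m+1)\ell^2T\le\tau/2$. By lemma~\ref{mono}, $G_X(o_{n(0)},o_{n(x)})$ is at least the correlation of the new network.

Now average over $W$ using (P1), and apply lemma~\ref{wells} to one bond after another. This is allowed because $2\rho\le e^{-12/\tau}$ for large $A$. We obtain
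\be\label{repair}
\E\,G_X(o_{n(0)},o_{n(x)})\ge\E\,G_N,
\ee
where the network $N$ has a new bond of resistance $\tau$ for \emph{every} $b\in M'$. From now on, $\gamma_b$ denotes this bond when $b\in M'$.

Let $\cA$ consist of the bonds in $\Lambda_0$ of the infinite cluster $\tilde\cC$ of $\tilde X$ which lie farther than $5\ell$ from $Y$ in the maximum norm. By (P2), they are unfrozen bonds of $N$. Freeze all other unfrozen bonds of $N$ at $2T$, which lowers $G_N$. The map $\Gamma:b\mapsto\gamma_b$ is now an admissible routing into $N$ of the complete coarse square with resistances $\tau$.

\paragraph{Vortices in the repaired network.}
Let $N_*$ be the square $\Lambda_0$ with resistance $t_e$ on $\cA$, $K_TT$ on the rest of $\tilde\cC$, and $KT$ elsewhere. Denote its norm by $\|\cdot\|_*$. Let $j$ be a real flow on $\Lambda_0$ with divergence $q(1_0-1_x)$, where $q\in\{0,1\}$. Let $\hat v$ be a coarse path from $n(0)$ to $n(x)$, and put $v=\Gamma\hat v$. We claim that for all $t$ in the window and all $u$ supported on $\cA$,
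\be\label{key}
\sqrt{2\Phi_N(u+qv)}\le\|u+j\|_*+\epsilon\|j\|_*+C_Tq,
\ee
with $\epsilon$ negligible.

An end $z$ of a bond of $\cA$ is connected to infinity in $\tilde X$, so it is connected to the circuit of its block. It is therefore joined to $o_{n(z)}$ by a path $\pi_z$ of $N$ inside $S^+_{n(z)}$. For a bond $e=(z,z')$ of $\Lambda_0$, let $\gamma_e$ be the image under $\Gamma$ of the step from $n(z)$ to $n(z')$, or zero if the two blocks coincide. For $e\in\cA$, the closed walk
\[
O_e=e+\pi_{z'}-\gamma_e-\pi_z
\]
satisfies $\|O_e\|_N^2\le C\ell^2T\le\tau$. Let $\hat j$ be the coarse flow obtained by summing $j$ across the sides of the blocks, and define
\[
J=\Gamma\hat j+\sum_{e\in\cA}j_eO_e.
\]

Lemmas~\ref{gauss}(c) and~\ref{FS} give
\[
\Phi_N\big(\Gamma(q\hat v-\hat j)\big)\le e^{-1/C\tau}|\hat j|^2\le\ell\,e^{-1/C\tau}|j|^2.
\]
Next, split the walks $O_e$ into $C\ell^2$ families, each with disjoint supports. Each family is an admissible image of independent loops of resistance $\tau$. For one such loop, Poisson summation gives $\Phi(a)\le Ce^{-2\pi^2/\tau}a^2$. By lemma~\ref{gauss}(b,c), we conclude that
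\be\label{vortex}
\Phi_N(qv-J)\le C\ell^2e^{-1/C\tau}|j|^2,\qquad\text{where }|j|^2\le2\|j\|_*^2/T.
\ee

On the other hand, summation by parts gives
\[
J-1_\cA j=\sum_{e\notin\cA}j_e\gamma_e-\sum_z{\rm div}(1_\cA j)(z)\,\pi_z,
\]
and ${\rm div}(1_\cA j)=q(1_0-1_x)-{\rm div}(1_{\cA^c}j)$. Each path has at most $C\ell^2$ bonds, and each bond is used by at most $C\ell^2$ terms. Since $K\ge K_T$,
\be\label{rest}
\|J-1_\cA j\|_N^2\le C\ell^4\Big(q+\sum_{e\notin\cA}j_e^2\Big)\le C\ell^4\Big(q+\frac{\|j\|_*^2}{K_TT}\Big).
\ee
Write $u+qv=(qv-J)+(u+1_\cA j)+(J-1_\cA j)$. Lemma~\ref{gauss}(a), together with (\ref{vortex}) and (\ref{rest}), proves (\ref{key}).

\paragraph{Comparison with the spin-wave network.}
We use (\ref{key}) twice. First take $q=1$, $u=0$, and let $j$ be the unit current of $N_*$, whose energy is $\cR_*(t)$. This gives
\be\label{first}
\Phi_N(v)\le\tfrac12(1+C\epsilon)\cR_*(t)+C_T.
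\ee

Next take $q=0$, and let $u$ be a small multiple of $u_e$, with $e\in\cA$. Let $-j$ be the orthogonal projection of $u$ onto the divergence free flows of $N_*$. The projection of $u_e$ has squared norm $1/(t_e+y_e)$, with $y_e$ computed in $N_*$. By (\ref{hess}),
\[
\langle k_e^2\rangle_N\ge\frac1{t_e+y_e}-\frac{C\epsilon}T.
\]
This says that $Z_N(0)\big/\big(Z_{\rm sw}\,e^{h\sum_es_e}\big)$ decreases with $t$, where $h=C\epsilon$ and $Z_{\rm sw}$ is that of $N_*$. By FKG, the annealed law of $N$ is dominated by the law $\nu_*$ of $N_*$ with the tilt $h$. Since $\cR_*$ increases with $t$, Jensen's inequality and (\ref{first}) yield
\be\label{second}
-\ln\E\,G_N\le\tfrac12(1+C\epsilon)\,\E\,\nu_*(\cR_*)+C_T.
\ee

The network $N_*$ is the $K$-network of $\tilde X$ in $\Lambda_0$, with the bonds of $\tilde\cC$ near $Y$ marked and $D_e^2=K_T$. By (P2), the region $Y$ is independent of $\tilde X$. So, given $\tilde X$, a bond is marked with probability at most $C\rho$, and $\rho K_T$ is negligible. By proposition~\ref{expansion}(b), we may replace $\nu_*(\cR_*)$ in (\ref{second}) by the value $\nu(\cR)$ for the unmarked $K$-network, at the cost of a negligible relative error.

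It remains to move the terminals to $0$ and $x$. For the $XY$ model,
\[
\langle\cos(\theta_z-\theta_{z''})\rangle\ge\langle\cos(\theta_z-\theta_{z'})\rangle\langle\cos(\theta_{z'}-\theta_{z''})\rangle.
\]
To see this, use rotation invariance to pin $\theta_{z'}=0$ in place of the boundary vertex. Then apply Ginibre's inequality to the cosines and Griffiths' inequality to the signs of the sines. By Harris' inequality, the averaged correlations obey the same bound. Moreover $o_{n(0)}$ and $o_{n(x)}$ take at most $9\ell^2$ values each, within distance $C\ell$ of $0$ and $x$. Hence the left side of (\ref{repair}) is at most $C_T\,\E\langle\cos(\theta_0-\theta_x)\rangle_\Lambda$.

Combine this with (\ref{repair}) and (\ref{second}). Let $\Lambda\uparrow\Z^2$, and then $\Lambda_0\uparrow\Z^2$. By proposition~\ref{unique} and (\ref{hom}),
\[
-\ln G_2(x)\le(1+\epsilon')\Big(\frac{\Omega_K(T)}{2\pi}+o(1)\Big)\ln|x|+C_T,
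\]
with $\epsilon'$ negligible uniformly in $K\ge K_T$. This completes the proof of proposition~\ref{bounds}.

\begin{thebibliography}{99}
\bibitem{Ginibre} J. Ginibre, Commun. Math. Phys. {\bf16} (1970) 310.
\bibitem{BFHP} B. Berche, A.I. Fari\~nas-S\'anchez, Yu. Holovatch and R. Paredes V., \emph{Influence of quenched dilution on the quasi-long-range ordered phase of the 2d XY model}, cond-mat/0309501.
\bibitem{KBH} O. Kapikranian, B. Berche and Yu. Holovatch, cond-mat/0611712; see also arXiv:1111.3939.
\bibitem{MBC} I. Maccari, L. Benfatto and C. Castellani, \emph{Disordered XY model: effective medium theory and beyond}, arXiv:1811.08734.
\bibitem{Kirkpatrick} S. Kirkpatrick, Rev. Mod. Phys. {\bf45} (1973) 574.
\bibitem{MS} O.A. McBryan and T. Spencer, Commun. Math. Phys. {\bf53} (1977) 299.
\bibitem{FS} J. Fr\"ohlich and T. Spencer, Commun. Math. Phys. {\bf81} (1981) 527.
\bibitem{BFLLS} J. Bricmont, J.-R. Fontaine, J.L. Lebowitz, E.H. Lieb and T. Spencer, Commun. Math. Phys. {\bf78} (1981) 545.
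\bibitem{OAI} OpenAI, \emph{BKT universality for height and planar spin fields} and \emph{The critical correlation exponent of the planar XY model}, preprints (2026), github.com/openai/math.
\bibitem{DG} P. Dario and C. Garban, \emph{Phase transitions for the XY model in non-uniformly elliptic and Poisson-Voronoi environments}, arXiv:2311.16546.
\bibitem{DEG} P. Dario, D. van Engelenburg and C. Garban, \emph{The impact of disorder and non-convex interactions on delocalisation of height functions}, arXiv:2604.24743.
\bibitem{Pei} Y.R. Pei, \emph{Correlation comparisons and critical curves for disordered XY models}, arXiv:2609.14201.
\bibitem{Yor} M. Yor, Z. Wahrsch. Verw. Gebiete {\bf53} (1980) 71.
\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled and J. Shapiro, \emph{Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models}, arXiv:2110.09498.
\bibitem{ADS} S. Andres, J.-D. Deuschel and M. Slowik, \emph{Green kernel asymptotics for two-dimensional random walks under random conductances}, Electron. Commun. Probab. {\bf25} (2020).
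\bibitem{Kesten} H. Kesten, \emph{Percolation Theory for Mathematicians} (Birkh\"auser, 1982).
\bibitem{WL} B.P. Watson and P.L. Leath, Phys. Rev. B {\bf9} (1974) 4893; Th.M. Nieuwenhuizen, P.F.J. van Velthoven and M.H. Ernst, Phys. Rev. Lett. {\bf57} (1986) 2477.
\bibitem{RSD} O. Regev and N. Stephens-Davidowitz, \emph{An inequality for Gaussians on lattices}, arXiv:1502.04796.
\bibitem{KP} V. Kharash and R. Peled, \emph{The Fr\"ohlich-Spencer proof of the Berezinskii-Kosterlitz-Thouless transition}, arXiv:1711.04720.
\bibitem{Mingo} J.A. Mingo and R. Speicher, J. Funct. Anal. {\bf262} (2012) 2272.
\bibitem{KKP} A.M. Khorunzhy, B.A. Khoruzhenko and L.A. Pastur, J. Math. Phys. {\bf37} (1996) 5033.
\bibitem{Grimmett} G. Grimmett, \emph{Percolation}, 2nd edition (Springer, 1999).
\bibitem{LSS} T.M. Liggett, R.H. Schonmann and A.M. Stacey, Ann. Probab. {\bf25} (1997) 71.
\end{thebibliography}

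\end{document}
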